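\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dN}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dW}{\mathsf{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\tp}{^{\intercal}}
\DeclareMathOperator{\Tr}{Tr}
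\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\opt}{opt}

\begin{document}

\title{Finite rank structure and large deviations for random tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for Gaussian tensors of dimension $N$, every event of probability $e^{-O(N)}$ is produced by a perturbation of bounded rank. More precisely, any law of relative entropy $O(N)$ is close in injective norm to a mixture of spiked models of bounded rank, with essentially no increase of entropy. This gives a variational formula for the Laplace transform of every function which is Lipschitz for the injective norm. For orthogonally invariant functions we obtain a Laplace principle with one rate function for all observables. It is defined on finite dimensional patterns which take the place of outlier eigenvalues. In particular, the injective norms of all tree polynomials converge and satisfy a large deviation principle.
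\end{abstract}

\section{Introduction}

Large Gaussian matrices are understood at three levels of precision. Voiculescu's theorem \cite{Voi} gives the traces of polynomials, the theorem of Haagerup and Thorbj{\o}rnsen \cite{HT} gives their norms, and large deviation theory gives the cost of an atypical spectrum. For a single matrix at speed $N$ the last picture is simple: a few eigenvalues leave the bulk and nothing else moves, see \cite{BDG}. For tensors, the first level is provided by the work of Gurau \cite{Gur} and by the free probability theory of Bonnin and Bordenave \cite{BB}, see also \cite{KMW}. However, a fixed trace invariant says little about the injective norm or about the other optimization problems attached to a tensor, and there is no spectral theorem to fall back on. This paper provides a substitute. We prove three things.

\begin{enumerate}[-]
\item Every law with relative entropy $O(N)$ with respect to a family of Gaussian tensors is, up to a small error in injective norm, a spiked law of bounded rank. No symmetry is assumed.
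\item The large deviations at speed $N$ of all invariant Lipschitz observables are governed by a single rate function, which does not depend on $N$.
\item Injective norms of tree polynomials, and more generally all nested min-max values, converge and satisfy a large deviation principle.
\end{enumerate}

We first introduce the objects involved and then give precise statements.

\subsection{Spiked tensors}

\paragraph{Tensors and norms.} Fix a finite list of orders $p_a\geq 1$, with maximum $p$. All constants may depend on this list. A family of real symmetric tensors $T=(T_a)$ is an element of $\cS^N=\bigoplus_a \mathrm{Sym}^{p_a}(\dR^N)$. We write $|\cdot|$ for all Euclidean norms, and
\[
\|T\|=\max_a\ \sup_{|x_i|\leq 1}\ \langle T_a,x_1\otimes\cdots\otimes x_{p_a}\rangle\ \leq\ |T|
\]
for the injective norm. \emph{Lipschitz} functions on $\cS^N$ are always Lipschitz for $\|\cdot\|$. The distance $\dW(Q,Q')$ between two laws on $\cS^N$ is the infimum of $\dE\|T-T'\|$ over their couplings. If $A\in\cS^k$ and $X$ is an $N\times k$ matrix, $A\cdot X\in\cS^N$ is obtained by applying $X$ to every leg. A function or a law is \emph{invariant} if it is unchanged by $T\mapsto T\cdot U$ for all $U\in\mathrm O(N)$.

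\paragraph{Wigner tensors and entropy.} In any Euclidean space, we call \emph{noise} a centered Gaussian vector with covariance $I/N$. Let $W$ be a noise in $\cS^N$ and let $\Gamma$ be its law. Its components are the independent Gaussian Wigner tensors of \cite{BB}, scaled so that their injective norm is of order one. Indeed, a net argument and Gaussian concentration give a constant $c_0$ such that
\begin{equation}\label{eq:tail}
\dE\|W\|\leq c_0,\qquad \dP(\|W\|\geq c_0+s)\leq e^{-Ns^2/2}.
\end{equation}
For a random vector $T$ with law $Q=\cL(T)$, we denote by $\Ent(T)=\Ent(Q)$ its relative entropy with respect to a noise, divided by $N$. We use two classical facts. By Talagrand's inequality \cite{Tal}, $T$ can be coupled with $W$ so that
\begin{equation}\label{eq:T2}
\dE|T-W|^2\leq 2\Ent(T).
\end{equation}
By the Gibbs variational principle,
\begin{equation}\label{eq:Gibbs}
\Lambda(\varphi):=\frac1N\log\dE\, e^{N\varphi(W)}=\max_Q\big(\dE_Q\varphi-\Ent(Q)\big),
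\end{equation}
and the maximum is attained at the \emph{tilt} $\Gamma^\varphi$, whose density with respect to $\Gamma$ is $e^{N(\varphi-\Lambda(\varphi))}$.

\paragraph{Spiked laws.} Let $V$ be a subspace of $\dR^N$, with orthogonal projection $P_V=I-P_V^\perp$. Let $\Pi_V=I-\Pi_V^\perp$ be the orthogonal projection of $\cS^N$ onto the span of the tensors $\sym(v_1\otimes\cdots\otimes v_{p_a-1}\otimes x)$ with $v_i\in V$ and $x\in\dR^N$. If $T_a$ is seen as a polynomial, $\Pi_VT_a$ records its values and its gradients on $V$. For a matrix, it consists of the rows and columns indexed by $V$. When $\dim V\leq k$, the tensor $\Pi_VT$ is supported on a subspace whose dimension is bounded in terms of $k$, and
\begin{equation}\label{eq:star}
|\Pi_VT|\leq C_k\|T\|.
\end{equation}

\begin{definition}[Spiked laws]
We denote by $\cQ_k$ the set of all mixtures of the laws of $Y+\Pi_V^\perp W$, where $\dim V\leq k$ and $Y=\Pi_VY$.
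\end{definition}

In words, one draws $V$ and the component $\Pi_VT$ in an arbitrary way, and fills in the rest with fresh Gaussian variables. This class contains the usual additive spiked models. These alone would not be enough, since adding an independent tensor cannot make the gradient at a given point small.

\paragraph{Patterns.} Invariant spiked laws have finitely many parameters. Let $(e_\alpha)_{\alpha\leq m}$ be a union of orthonormal bases of the spaces $\mathrm{Sym}^{p_a-1}(\dR^k)$, and write $p_\alpha=p_a$ if $e_\alpha$ belongs to the $a$-th space. Let $X$ be a frame, that is an $N\times k$ matrix with $X\tp X=I$, and let $V$ be its range. For $y\in\dR^{N\times m}$ with columns $y_\alpha$, set
\begin{equation}\label{eq:J}
J_Xy=\sum_\alpha\sqrt{p_\alpha}\,\sym\big((e_\alpha\cdot X)\otimes P_V^\perp y_\alpha\big)\in\cS^N.
\end{equation}
Then $|J_Xy|=|P_V^\perp y|$, and the range of $\Pi_V$ is the orthogonal sum of $\cS^k\cdot X$ and of the range of $J_X$. A \emph{pattern} is a triple $\tau=(k,A,\Sigma)$, where $A\in\cS^k$ and $\Sigma$ is a positive definite $m\times m$ matrix. It defines in each dimension $N\geq k$ the random family
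\[
W^\tau=A\cdot X+J_X(g\,\Sigma^{1/2})+(I-J_XJ_X^*)W,
\]
where $X$ is a uniform frame, $g$ is a noise in $\dR^{N\times m}$, and $X,g,W$ are independent. Its law is in $\cQ_k$. It is equal to $\Gamma$ when $A=0$ and $\Sigma=I$.

\subsection{Main results}

\paragraph{Finite rank structure.} Our main theorem is the following.

\begin{theorem}\label{th:structure}
For all $K,\veps>0$ there is an integer $k$ with the following property. For every $N$ and every law $Q$ on $\cS^N$ with $\Ent(Q)\leq K$, there is $Q'\in\cQ_k$ such that
\[
\dW(Q,Q')\leq\veps\qquad\text{and}\qquad\Ent(Q')\leq\Ent(Q)+\veps.
\]
\end{theorem}

For instance, $Q$ may be the law of $W$ conditioned on any event of probability at least $e^{-KN}$. The event is then reproduced, up to $\veps$ and at the same cost, by planting a structure of bounded rank. The injective norm cannot be replaced by the Euclidean norm, as one sees by adding $I/\sqrt N$ to a Wigner matrix. Theorem \ref{th:structure} will be deduced from its dual form.

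\begin{theorem}\label{th:variational}
For all $\lambda,\veps>0$ there is an integer $k$ such that, for every $N$ and every $\lambda$-Lipschitz function $\varphi$ on $\cS^N$,
\[
0\leq\Lambda(\varphi)-\sup_{Q\in\cQ_k}\big(\dE_Q\varphi-\Ent(Q)\big)\leq\veps.
\]
\end{theorem}

The closest earlier results belong to the theory of nonlinear large deviations of Chatterjee and Dembo \cite{CD}, Eldan \cite{Eld}, Austin \cite{Aus} and Augeri \cite{Aug}. In Gaussian space, this theory approximates a tilt by a mixture of translates of $\Gamma$, with an error controlled by the Gaussian width of the set of gradients. Here the width is of order $N$, which is the size of the main term, and the mean field formula is false. Already for a small multiple of the top eigenvalue of a matrix, the maximum in \eqref{eq:Gibbs} is not approached by translates. Theorems \ref{th:structure} and \ref{th:variational} describe this critical regime.

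One consequence is that the tensor, seen from any point whatsoever, looks like a spiked model.

\begin{corollary}\label{cor:point}
For every $\veps>0$ there is $k$ with the following property. Let $x$ be any random vector of the unit ball of $\dR^N$, coupled with $W$ in any way. There are a random family $W'$ and a random subspace $V$ such that $\dim V\leq k$, $\mathrm{dist}(x,V)\leq\veps$, $\dE\|W-W'\|\leq\veps$ and, given $(V,\Pi_VW')$, the family $\Pi_V^\perp W'$ is a noise in the range of $\Pi_V^\perp$.
\end{corollary}

The point $x$ may be a ground state, a Gibbs sample, or the position of a dynamics after an arbitrarily long time. For Gibbs samples of certain spherical spin glasses, explicit descriptions by Gaussian conditioning were obtained by Dembo and Subag \cite{DS}.

\paragraph{A Laplace principle for invariant observables.} Under invariance, the dimension disappears from the variational problem.

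\begin{theorem}\label{th:laplace}
For every pattern $\tau$, the limit $\cI(\tau)=\lim_N\Ent(W^\tau)$ exists. For all $\lambda,\veps>0$ there are a finite set of patterns $\cT$ and an integer $N_0$ such that, for $N\geq N_0$ and every invariant $\lambda$-Lipschitz function $\varphi$ on $\cS^N$,
\[
\Big|\frac1N\log\dE\, e^{N\varphi(W)}-\max_{\tau\in\cT}\big(\dE\varphi(W^\tau)-\cI(\tau)\big)\Big|\leq\veps.
\]
\end{theorem}

Patterns thus play the part of outliers for matrices, or of step graphons in the theorem of Chatterjee and Varadhan \cite{CV}. Finitely many of them determine any invariant observable, however complicated its definition.

\begin{corollary}\label{cor:finite}
For all $K,\veps>0$ there is a finite set of patterns $\cT$ such that the following holds for large $N$. If $\varphi,\varphi'$ are invariant and $1$-Lipschitz, and $|\dE\varphi(W^\tau)-\dE\varphi'(W^\tau)|\leq\veps$ for all $\tau\in\cT$, then $\dP(|\varphi(W)-\varphi'(W)|>2\veps)\leq e^{-KN}$.
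\end{corollary}

\paragraph{Norms and min-max values.} Let $\mathbf s(T,x_1,\ldots,x_d)$ be the list of all scalars $\langle v_1,v_2\rangle$ and $\langle T_a,v_1\otimes\cdots\otimes v_{p_a}\rangle$, where the $v_i$ range over the vectors $x_1,\ldots,x_d$ and the components of $T$ of order one. A \emph{min-max function} of depth $d$ is a function
\[
\varphi(T)=\opt_{|x_1|\leq1}\cdots\opt_{|x_d|\leq1}f\big(\mathbf s(T,x_1,\ldots,x_d)\big),
\]
where each $\opt$ is a maximum or a minimum, and $f$ is locally Lipschitz and does not depend on $N$.

\begin{theorem}\label{th:minmax}
Assume that, for each $R$, the function $\varphi$ coincides with a min-max function on $\{\|T\|\leq R\}$. Then for every pattern $\tau$, $\varphi(W^\tau)$ converges in probability to a constant $\varphi(\tau)$. Moreover $\varphi(W)$ satisfies a large deviation principle at speed $N$. The rate function is the lower semicontinuous envelope of $s\mapsto\inf\{\cI(\tau):\varphi(\tau)=s\}$.
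\end{theorem}

This applies to the injective norm of any linear combination of maps, in the sense of \cite{BB}, whose underlying graphs are trees. Indeed, the value of a tree on given vectors is computed by successive contractions $v=T_a[v_1,\ldots,v_{p_a-1}]$. Each of them can be imposed by maximizing over $v$ with a penalty $C_R|v-T_a[v_1,\ldots,v_{p_a-1}]|$, and this norm is itself an optimum over the unit ball. Spherical constraints are imposed by penalties as well.

Several special cases and relatives of Theorem \ref{th:minmax} are known, with more explicit answers. Large deviations for norms of polynomials in Gaussian matrices are due to Guionnet, Husson and Reker \cite{GHR}. Upper deviations of spin glass ground states are computed in \cite{HS,CGKLM}. Limits of non-convex spin glass free energies were recently identified in \cite{CM,CHI}.

Our results have three limitations. They concern Gaussian entries. The integer $k$ comes from an iterated pigeonhole argument and is enormous. Finally, we obtain $\cI(\tau)$ as a limit and give no closed formula for it.

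\subsection{Organisation of the paper}

Section \ref{sec:affine} shows that Gaussian tensors remain almost spiked after conditioning on a noisy multi-affine observation. In Section \ref{sec:tilt}, a Langevin dynamics reduces every Lipschitz tilt to this situation, and we prove Theorems \ref{th:structure} and \ref{th:variational}. Section \ref{sec:pattern}, which can be read separately, proves the existence of $\cI(\tau)$. Section \ref{sec:invariant} contains the proofs of Theorems \ref{th:laplace} and \ref{th:minmax}.

\section{Conditioning on a multi-affine observation}\label{sec:affine}

\subsection{Approximation by spiked tensors}

Probability spaces are enlarged without mention. Let $\Theta$ be a random variable. We say that $T'$ is \emph{$k$-spiked given $\Theta$} if there is a random subspace $V$ with $\dim V\leq k$ such that, given $(\Theta,V,\Pi_VT')$, the family $\Pi_V^\perp T'$ is a noise in the range of $\Pi_V^\perp$. For trivial $\Theta$ this means that $\cL(T')\in\cQ_k$. The property is preserved if $\Theta$ is replaced by a function of $\Theta$. It is also preserved, with $k+j$ in place of $k$, if we add to $V$ a subspace of dimension $j$ determined by $(\Theta,V)$. Hence we may also add to $T'$ a function of $\Theta$ supported on a subspace of dimension $j$.

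\begin{definition}
A $(k,\eta,\gamma)$-approximation of $T$ given $\Theta$ is a decomposition $T=T'+D+D'$, where $T'$ is $k$-spiked given $\Theta$, $\dE|D|^2\leq\eta^2$ and $\dE\|D'\|^2\leq\gamma^2$.
\end{definition}

To control entropy we will need $\gamma$ to be small in terms of $k$. The Euclidean error $D$ makes this possible, as in the strong regularity lemma \cite{AFKS}. A tuple of families is again a family, so these definitions apply to tuples.

\begin{proposition}\label{prop:affine}
Let $n\geq0$, $M,\eta>0$, and let $\gamma:\dN\to(0,1]$ be non-increasing. There is $k_*$ such that the following holds for all $N$. Let $W^1,\ldots,W^n$ be noises in $\cS^N$, let $\Xi$ be a noise in a Euclidean space $\cH$, and let $\omega$ be a random variable, all independent. Let
\[
Z=F(\omega,W^1,\ldots,W^n)+\Xi,
\]
where $F$ is affine in each $W^j$ and $\dE|F|^2\leq M$. Then, for some $k\leq k_*$, the tuple $(W^1,\ldots,W^n)$ has a $(k,\eta,\gamma(k))$-approximation given $(\omega,Z)$.
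\end{proposition}

Note that $k_*$ does not depend on the dimension of $\cH$.

\subsection{Gaussian tensors of bounded Euclidean norm}

For $T\in\cS^N$, let $\Mat(T)$ be the matrix with $N$ rows obtained by unfolding each $T_a$ along its first leg and placing the results side by side. Set $\mu(T)=\Mat(T)\Mat(T)\tp$, so that $\Tr\mu(T)=|T|^2$.

\begin{lemma}\label{le:flat}
Let $G$ be a centered Gaussian vector in $\cS^N$ and $\mu=\dE\mu(G)$. If $\Tr\mu\leq1$ and $\|P_V^\perp\mu P_V^\perp\|_\HS\leq\delta\leq1$, then $\dE\|\Pi_V^\perp G\|^2\leq C\delta^{1/6}$.
\end{lemma}

\begin{proof}
Write $I=P_V+P_V^\perp$ on each leg. Then $\Pi_V^\perp G_a$ is the sum of the terms in which at least two legs carry $P_V^\perp$. Hence $\|\Pi_V^\perp G\|\leq2^p\sup|G_a[y,y']|$, where brackets denote contraction of legs, and the supremum is over $a$ with $p_a\geq2$ and unit vectors $y,y'\perp V$.

We may assume $\delta>0$. Let $n=\lfloor\delta^{-1/3}\rfloor$ and write $G=n^{-1/2}\sum_{i\leq n}G^i$, with independent copies $G^i$ of $G$. Let $P_i$ be the spectral projection of $P_V^\perp\mu(G^i)P_V^\perp$ on $(n^{-2},\infty)$. For a unit vector $y\perp V$ we have $|G^i_a[y-P_iy]|\leq1/n$. Since $G^i_a$ is symmetric, $|G_a^i[y,y']|\leq|G^i|\,|P_iy|\,|P_iy'|+2/n$. By Cauchy--Schwarz,
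\[
\sup|G_a[y,y']|\leq n^{-1/2}\big(\kappa\max_i|G^i|+2\big),\qquad\kappa=\Big\|\sum_iP_i\Big\|_\op\leq n.
\]
The number $\kappa$ is also the norm of the block matrix $(P_iP_j)_{i,j}$, so $\kappa\leq1+(\sum_{i\neq j}\Tr P_iP_j)^{1/2}$. As $P_i\preceq n^2P_V^\perp\mu(G^i)P_V^\perp$, independence gives $\dE\Tr P_iP_j\leq n^4\delta^2$ for $i\neq j$. Thus $\dE\kappa^2\leq4$. Finally $\max_i|G^i|^2\leq\sqrt n+n^{-3}\sum_i|G^i|^{14}$ and $\dE|G|^{14}\leq C$. Therefore $\dE[\kappa^2\max_i|G^i|^2]\leq4\sqrt n+C$, and $\dE\|\Pi_V^\perp G\|^2\leq Cn^{-1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:affine}}

We use induction on $n$, the case $n=0$ being empty. Write $W^{<n}=(W^1,\ldots,W^{n-1})$ and $F=F_0+BW^n$, where $F_0$ and the linear map $B:\cS^N\to\cH$ depend on $(\omega,W^{<n})$ and are multi-affine in $W^{<n}$. We have $\dE\|B\|_\HS^2/N\leq M$. The observation only sees $W^n$ through $B$. We locate the important directions of $B$ by sampling, because the samples are again multi-affine observations.

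\emph{Step 1: choice of a subspace.} Let $G=B^*\Xi'$, where $\Xi'$ is a new noise in $\cH$. If $(f_j)$ is an orthonormal basis of $\cH$, then $\mu:=\dE[\mu(G)\mid B]=N^{-1}\sum_j\mu(B^*f_j)$ and $\dE\Tr\mu\leq M$. With new standard Gaussian vectors $\zeta_{ij}$ and new noises $g_i$ in $\dR^N$, set
\[
z_i=N^{-1/2}\sum_j\Mat(B^*f_j)\zeta_{ij}+g_i,\qquad V_\ell=\mathrm{span}(z_1,\ldots,z_\ell).
\]
Given $B$, the $z_i$ are independent centered Gaussian vectors with covariance $\tilde\mu=\mu+I/N$. The matrix $\ell^{-1}\sum_{i\leq\ell}z_iz_i\tp$ vanishes on $V_\ell^\perp$, hence
\[
\dE\big[\|P_{V_\ell}^\perp\tilde\mu P_{V_\ell}^\perp\|_\HS^2\bigm|B\big]\leq\dE\Big[\big\|\tilde\mu-\ell^{-1}\textstyle\sum_{i\leq\ell}z_iz_i\tp\big\|_\HS^2\Bigm|B\Big]\leq\dfrac{2(\Tr\tilde\mu)^2}{\ell}.
\]
We apply Lemma \ref{le:flat} to $G/\sqrt{\Tr\tilde\mu}$, conditionally on $B$ and the $z_i$. With Jensen's inequality, this gives
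\begin{equation}\label{eq:flat}
\dE\|\Pi_{V_\ell}^\perp G\|^2\leq C(M+1)\ell^{-1/12}.
\end{equation}
Let $k_*(\ell)$ be the constant given by the induction hypothesis for $n-1$, $(\ell+1)M$, $\eta/2$ and the function $\gamma(\cdot+\ell)/2$. Set $\ell_0=1$, and choose $\ell_{i+1}>\ell_i$ so large that the right side of \eqref{eq:flat} at $\ell_{i+1}$ is at most $\gamma(k_*(\ell_i)+\ell_i)^2/8$. The projections $\Pi_{V_\ell}$ increase with $\ell$, and $\dE|G|^2\leq M$. So there is $i\leq8M/\eta^2$ such that, with $\ell=\ell_i$, $V=V_{\ell_i}$ and $V'=V_{\ell_{i+1}}$,
\begin{equation}\label{eq:two}
\dE|(\Pi_{V'}-\Pi_V)G|^2\leq\eta^2/8,\qquad\dE\|\Pi_{V'}^\perp G\|^2\leq\gamma(k_*(\ell)+\ell)^2/8.
\end{equation}
We set $\Theta=(\omega,Z,z_1,\ldots,z_\ell,\Pi_VW^n)$.

\emph{Step 2: the first $n-1$ families.} The vector $Z'=(Z,z_1,\ldots,z_\ell)$ is an observation of $W^{<n}$ of the required form, with auxiliary variable $\omega'=(\omega,W^n,(\zeta_{ij})_{i\leq\ell,j})$ and bound $(\ell+1)M$. Moreover $\Theta$ is a function of $(\omega',Z')$. By induction, for some $k'\leq k_*(\ell)$, the tuple $W^{<n}$ has a $(k',\eta/2,\gamma(k'+\ell)/2)$-approximation given $\Theta$. Call $V''$ its subspace.

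\emph{Step 3: the last family.} Let $\cG$ be generated by $\omega$, $W^{<n}$, all the $z_i$, and $\Pi_VW^n$. Given $\cG$, the vectors $\Pi_V^\perp W^n$ and $\Xi$ are independent noises in their respective spaces. With $B_1=B\Pi_V^\perp$, Gaussian regression gives
\[
\Pi_V^\perp W^n=B_1^*\Xi_1+R,\qquad\Xi_1=(I+B_1B_1^*)^{-1}(B_1W^n+\Xi),
\]
where $\Xi_1$ and $R$ are independent centered Gaussian vectors given $\cG$. The covariance of $\Xi_1$ is at most $I/N$, and $Z$ is determined by $\cG$ and $\Xi_1$. Let $\Xi_2$ be a copy of $\Xi_1$, independent of $(\Xi_1,R)$ given $\cG$, and put
\[
\widetilde W^n=\Pi_VW^n+B_1^*\Xi_2+R.
\]
Given $(\cG,Z)$, and thus given $(\Theta,W^{<n})$, the family $\Pi_V^\perp\widetilde W^n$ is a noise in the range of $\Pi_V^\perp$. The error is
\[
W^n-\widetilde W^n=(\Pi_{V'}-\Pi_V)B^*(\Xi_1-\Xi_2)+\Pi_{V'}^\perp B^*(\Xi_1-\Xi_2).
\]
Given $\cG$, the covariance of $\Xi_1-\Xi_2$ is at most that of $\sqrt2\,\Xi'$. The mean of a convex function of a centered Gaussian vector increases with the covariance. So by \eqref{eq:two}, the first term is at most $\eta/2$ in $L^2$ for $|\cdot|$, and the second is at most $\gamma(k'+\ell)/2$ in $L^2$ for $\|\cdot\|$.

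We glue the couplings of Steps 2 and 3 so that they are independent given $(\Theta,W^{<n})$. Then $\Pi_V^\perp\widetilde W^n$ is still a noise given $\Theta$, $V''$ and the approximant of $W^{<n}$. The full approximant is therefore spiked given $\Theta$, with subspace $V+V''$. This is the required approximation with $k=k'+\ell$, which is bounded in terms of $(n,M,\eta,\gamma)$. \qed

\section{Lipschitz tilts}\label{sec:tilt}

\subsection{Approximation of a tilt}

Let $\varphi$ be $\lambda$-Lipschitz. By Jensen's inequality, the density of $\Gamma^\varphi$ is at most $e^{N\lambda(\|T\|+c_0)}$. With \eqref{eq:tail}, we get for $T$ of law $\Gamma^\varphi$
\begin{equation}\label{eq:moments}
\dE\|T\|^4\leq C_\lambda,\qquad\Ent(T)\leq C_\lambda.
\end{equation}

\begin{proposition}\label{prop:tilt}
Let $\lambda,\eta>0$ and let $\gamma:\dN\to(0,1]$ be non-increasing. There is $k_*$ such that the following holds for every $N$ and every $\lambda$-Lipschitz $\varphi$. There are a $\lambda$-Lipschitz function $\bar\varphi$ with $\sup|\bar\varphi-\varphi|\leq\eta$, and $k\leq k_*$, such that a family of law $\Gamma^{\bar\varphi}$ has a $(k,\eta,\gamma(k))$-approximation. If $\varphi$ is invariant, so is $\bar\varphi$.
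\end{proposition}

Until the end of its proof, $C$ denotes constants depending on $\lambda$ and $\eta$. The gradient of a $\lambda$-Lipschitz function lies in the ball $\cB$ of radius $\lambda$ for the norm dual to $\|\cdot\|$. This ball is the convex hull of the tensors $\lambda\sym(x_1\otimes\cdots\otimes x_{p_a})$ with $|x_i|\leq1$. By Maurey's sampling argument, each point of $\cB$ is within Euclidean distance $\lambda/\sqrt j$ of an average of $j$ such tensors. Discretizing the $x_i$, we obtain a set $\cN$ of at most $e^{CN}$ families, each supported on a subspace of dimension at most $j_0=j_0(\lambda,\eta)$, such that every point of $\cB$ is within Euclidean distance $\eta$ of $\cN$.

\subsection{Smoothing and Langevin dynamics}

The first lemma combines the regularization of Lasry and Lions \cite{LL} with the bound of a Hessian by a Gaussian width, an idea from \cite{Eld}.

\begin{lemma}\label{le:smooth}
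There is a smooth $\lambda$-Lipschitz function $\bar\varphi$, invariant if $\varphi$ is, such that everywhere
\[
|\bar\varphi-\varphi|\leq\eta,\qquad\|\nabla^2\bar\varphi\|_\op\leq C,\qquad\|\nabla^2\bar\varphi\|_\HS^2\leq CN.
\]
\end{lemma}

\begin{proof}
For $\theta>0$, let
\[
\varphi_1(T)=\sup_{S}\inf_{S'}\Big(\varphi(T+S+S')+\frac{|S'|^2}{2\theta}-\frac{|S|^2}{\theta}\Big),\qquad\bar\varphi(T)=\dE\varphi_1(T+\theta W).
\]
Both functions are built from translates of $\varphi$, so they are $\lambda$-Lipschitz. They are within $(\lambda^2+c_0\lambda)\theta$ of $\varphi$, and we take $\theta$ so that this equals $\eta$. The inf-convolution is $1/\theta$-semiconcave, so its sup-convolution $\varphi_1$ is both $2/\theta$-semiconvex and $2/\theta$-semiconcave \cite{LL}. Hence $\|\nabla^2\bar\varphi\|_\op\leq2/\theta$. For any orthogonal transformation $U$ of the Euclidean space $\cS^N$, Gaussian integration by parts gives
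\[
\frac\theta N\Tr\big(U\tp\nabla^2\bar\varphi(T)\big)=\dE\langle\nabla\varphi_1(T+\theta W),UW\rangle\leq\lambda\dE\|UW\|\leq\lambda c_0,
\]
because $UW$ is a noise. The trace norm of the Hessian is thus at most $\lambda c_0N/\theta$. The squared Hilbert--Schmidt norm is at most the product of the trace norm and the operator norm.
\end{proof}

We next represent the tilt as a noise plus a shift which depends regularly on this noise.

\begin{lemma}\label{le:langevin}
There are a random variable $\omega$ independent of $W$, a function $S(\omega,W)\in\cB$ with $\|\nabla_WS\|_\HS^2\leq CN$, and a family $T$ of law $\Gamma^{\bar\varphi}$, such that $\dE|T-W-S|^2\leq(3\eta)^2$.
\end{lemma}

\begin{proof}
Consider the diffusion $dT_t=(\nabla\bar\varphi(T_t)-T_t)dt+\sqrt{2/N}\,d\beta_t$, where $\beta$ is a standard Brownian motion in $\cS^N$, started from its stationary law $\Gamma^{\bar\varphi}$. Then
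\[
T_t=e^{-t}T_0+G_t+S_t,\qquad G_t=\sqrt{2/N}\int_0^te^{u-t}d\beta_u,\qquad S_t=\int_0^te^{u-t}\nabla\bar\varphi(T_u)du\in\cB.
\]
Fix $s>0$, put $c=\sqrt{1-e^{-2s}}$, $W=G_s/c$ and $S=S_s$. By regression, $G_t=c_tW+G'_t$ with $0\leq c_t\leq1$, where the process $G'$ is independent of $W$. For fixed $\omega=(T_0,G')$, the path $(T_t)$ solves an integral equation with parameter $W$. Lemma \ref{le:smooth} and Gronwall's inequality give $\|\nabla_WT_t\|_\op\leq e^{Ct}$, and so $\|\nabla_WS\|_\HS\leq e^{Cs}\sqrt{CN}$.

It remains to deal with $e^{-s}T_0$, which is not small in Euclidean norm. Let $\hat S$ be a nearest point to $S$ in $\cN$. As $T_0$ and $W$ are independent, the mutual information between $T_0$ and $(W,\hat S)$ is at most $\log\#\cN$. With \eqref{eq:moments}, we find
\[
\dE\,\Ent\big(\cL(T_0\mid W,\hat S)\big)\leq\Ent(T_0)+N^{-1}\log\#\cN\leq C,
\]
and this constant does not depend on $s$. By \eqref{eq:T2}, applied conditionally, there is a noise $W_0$ independent of $(W,\hat S)$ with $\dE|T_0-W_0|^2\leq2C$. Choose $s$ such that $2Ce^{-2s}\leq\eta^2$. Then $T_s$ is within $2\eta$, in $L^2$, of $e^{-s}W_0+cW+\hat S$.

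The law of this last sum is unchanged if we now take $W_0$ independent of $(\omega,W)$. It is then within $\eta$ of $\widetilde W+S$, where $\widetilde W=cW+e^{-s}W_0$ is a noise. Finally $W=c\widetilde W+e^{-s}W_1$, where $W_1=e^{-s}W-cW_0$ is independent of $\widetilde W$. The lemma follows with $\widetilde W$ in place of $W$ and $(\omega,W_1)$ in place of $\omega$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tilt}}

Take $T$, $W$ and $S$ from Lemma \ref{le:langevin}. Write $W=n^{-1/2}\sum_{j\leq n}W^j$ with independent noises $W^j$. For fixed $\omega$, let $F$ be the orthogonal projection in $L^2$ of $S$ on the functions which are affine in each $W^j$. Let $S^{(d)}$ be the component of $S$ in the $d$-th Wiener chaos of $W$. The projection keeps the terms of $S^{(d)}$ whose $d$ factors come from distinct $W^j$. They carry a fraction $n(n-1)\cdots(n-d+1)/n^d$ of its squared norm, so the lost fraction is at most $\min(1,d^2/n)\leq d/\sqrt n$. Therefore $\dE|F|^2\leq\lambda^2$ and
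\[
\dE|S-F|^2\leq\frac1{\sqrt n}\sum_dd\,\dE|S^{(d)}|^2=\frac{\dE\|\nabla_WS\|_\HS^2}{N\sqrt n}\leq\frac C{\sqrt n}.
\]

Let $\sigma>0$ and $Z=F/\sigma+\Xi$, where $\Xi$ is a new noise in $\cS^N$. Let $S'$ be the Euclidean projection of $\sigma Z$ on the convex set $\cB$. Since $S\in\cB$,
\[
|S'-S|^2\leq\langle S'-S,\sigma Z-S\rangle\leq|S'-S|\,|F-S|+2\lambda\sigma\|\Xi\|.
\]
Thus $\dE|S'-S|^2\leq C/\sqrt n+4\lambda\sigma c_0$. We fix $n$ and $\sigma$ so that this is at most $\eta^2$. Let $S''$ be a nearest point to $S'$ in $\cN$. It is a function of $Z$.

We apply Proposition \ref{prop:affine} to $Z$, with $M=\lambda^2/\sigma^2$ and the function $\gamma(\cdot+j_0)/\sqrt n$. Summing the $n$ families, we get a $(k,\eta,\gamma(k+j_0))$-approximation $W=W'+D+D'$ given $Z$. The family $W'+S''$ is $(k+j_0)$-spiked, and it gives a $(k+j_0,6\eta,\gamma(k+j_0))$-approximation of $T$. It remains to replace $\eta$ by $\eta/6$. \qed

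\subsection{Entropy of the approximant}

For $0<\rho<1$, write $T_\rho=\rho T+\sqrt{1-\rho^2}\,W$, where $W$ is independent of all other variables. If $T$ is $k$-spiked, so is $T_\rho$.

\begin{lemma}\label{le:entropy}
Let $T=T'+D+D'$ be a $(k,\eta,\gamma)$-approximation with $\eta,\gamma\leq1$ and $\Ent(T)\leq K$. Then
\[
\dE\|T-T'_\rho\|\leq\eta+\gamma+C_K\sqrt{1-\rho},\qquad\Ent(T'_\rho)\leq\Ent(T)+\frac{\eta^2}{2(1-\rho^2)}+C_{k,K,\rho}\,\gamma.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tail} and \eqref{eq:T2}, $\dE\|T'\|^2\leq C_K$. This gives the first inequality. For the second, let $T''=T-D$. We compare the pair $(T,T''_\rho)$ with the pair $(\Xi,\Xi_\rho)$, where $\Xi$ is a noise. The chain rule and the convexity of relative entropy give
\begin{equation}\label{eq:harnack}
\Ent(T''_\rho)\leq\Ent(T)+\frac{\rho^2\,\dE|D|^2}{2(1-\rho^2)}.
\end{equation}
Let $V$ be the subspace of $T'$ and $Y=\Pi_VT'$. By \eqref{eq:star}, $\dE|Y|^2\leq C_{k,K}$. The density of $T'_\rho$ with respect to $\Gamma$ is
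\[
e^{N\ell(S)}=\dE_{V,Y}\,e^{Nh_{V,Y}(S)},\qquad h_{V,Y}(S)=\frac{|\Pi_VS|^2}2-\frac{|\Pi_VS-\rho Y|^2}{2(1-\rho^2)}+c_V,
\]
where $c_V$ does not depend on $S$. Let $\langle\cdot\rangle_S$ be the conditional expectation over $(V,Y)$ given $T'_\rho=S$. By Jensen's inequality and \eqref{eq:star}, for all $S$ and $S'$,
\[
\ell(S+S')-\ell(S)\geq\big\langle h_{V,Y}(S+S')-h_{V,Y}(S)\big\rangle_S\geq-C_{k,\rho}\|S'\|\big(\|S\|+\|S'\|+\langle|Y|\rangle_S\big).
\]
We take $S=T'_\rho$ and $S'=\rho D'$, so that $S+S'=T''_\rho$. Since $\Lambda(\ell)=0$, the variational principle \eqref{eq:Gibbs} and Cauchy--Schwarz give
\[
\Ent(T''_\rho)\geq\dE\ell(T''_\rho)\geq\dE\ell(T'_\rho)-C_{k,K,\rho}\gamma=\Ent(T'_\rho)-C_{k,K,\rho}\gamma.
\]
Together with \eqref{eq:harnack}, this is the claim.
\end{proof}

\subsection{Proofs of Theorem \ref{th:structure}, Theorem \ref{th:variational} and Corollary \ref{cor:point}}

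\begin{proof}[Proof of Theorem \ref{th:variational}]
The lower bound is \eqref{eq:Gibbs}. Take $\bar\varphi$ and $T=T'+D+D'$ from Proposition \ref{prop:tilt}. Then $\Lambda(\varphi)\leq\dE\varphi(T)-\Ent(T)+2\eta$, and $\Ent(T)\leq C_\lambda$. We choose $\rho$ close to $1$, then $\eta$ small, and then the function $\gamma$ small enough at each $k$. In this order, all errors in Lemma \ref{le:entropy} can be made as small as we like. We get $\Lambda(\varphi)\leq\dE\varphi(T'_\rho)-\Ent(T'_\rho)+\veps$, and $\cL(T'_\rho)\in\cQ_{k_*}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:structure}]
Let $\lambda=(K+\veps)/\veps$ and take $k$ from Theorem \ref{th:variational} with error $\veps/2$. By Kantorovich--Rubinstein duality, $\dW$ comes from a norm on the signed measures with total mass zero and finite first moment. The dual space consists of the Lipschitz functions modulo constants. For signed measures $Q_1$ of total mass one and finite first moment, set
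\[
\Psi(Q_1)=\inf_{Q'\in\cQ_k}\big(\Ent(Q')+\lambda\,\dW(Q_1,Q')\big).
\]
Since $\cQ_k$ and $\Ent$ are convex, $\Psi$ is convex, and it is $\lambda$-Lipschitz for $\dW$. By the Hahn--Banach theorem it has a subgradient at $Q$, which is a $\lambda$-Lipschitz function $\varphi$. Hence $\Ent(Q')\geq\Psi(Q')\geq\Psi(Q)+\dE_{Q'}\varphi-\dE_Q\varphi$ for all $Q'\in\cQ_k$ of finite entropy. By Theorem \ref{th:variational} and \eqref{eq:Gibbs},
\[
\Psi(Q)\leq\dE_Q\varphi-\Lambda(\varphi)+\veps/2\leq\Ent(Q)+\veps/2.
\]
So some $Q'\in\cQ_k$ satisfies $\Ent(Q')+\lambda\dW(Q,Q')\leq\Ent(Q)+\veps$. Both inequalities of the theorem follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
We may assume $\veps\leq1$. Round $x$ to a point $\hat x$ of an $\veps$-net with at most $(3/\veps)^N$ elements. Given a value of $\hat x$ of probability at least $\veps^2(\veps/3)^N$, the entropy $\Ent$ of the conditional law of $W$ is bounded in terms of $\veps$. We take $W'$ from Theorem \ref{th:structure}. The other values have total probability at most $\veps^2$, and there we let $W'$ be an independent noise. In both cases we add $\hat x$ to $V$. Then $\dE\|W-W'\|\leq C\veps$, and we rename $\veps$.
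\end{proof}

\section{Entropy of a pattern}\label{sec:pattern}

In this section we fix a pattern $\tau=(k,A,\Sigma)$, on which constants may depend.

\begin{proposition}\label{prop:limit}
The sequence $\Ent(W^\tau)$ converges as $N\to\infty$.
\end{proposition}

For additive spikes, limits of this kind are obtained by Chen, Mourrat and Xia \cite{CMX} through a convexity argument. We also need spikes in the covariance, and we use monotonicity instead. We compare two dimensions along a path chosen adaptively, in the spirit of Barbier and Macris \cite{BM}. The linearization that defines the path is the one used in uniqueness proofs for Hamilton--Jacobi equations, see \cite{Mou}.

\subsection{An interpolating model}

Write $\Sigma=\rho^2\Sigma_0+(1-\rho^2)I$ with $0<\rho<1$ and $\Sigma_0\succeq0$. The hidden variables are a uniform frame $X$ and $y=g\Sigma_0^{1/2}$, where $g$ is an independent noise in $\dR^{N\times m}$. A \emph{channel} consists of a vector $M$ in a Euclidean space $\cH$ and a linear map $B:\dR^{N\times m}\to\cH$, both continuous functions of $X$, with $\|B\|_\op^2\leq(1+\rho^2)/2$. Its output and its residual are
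\[
O=M+By+(I-BB^*)^{1/2}\Xi,\qquad r=(I-B^*B)^{-1}\big(y-B^*(O-M)\big),
\]
where $\Xi$ is an independent noise. We have $r=y-(I-B^*B)^{-1/2}B^*\Xi$. So given $X$, the residual is a centered Gaussian vector with covariance at most $C/N$.

\begin{lemma}\label{le:channel}
Let $e^{N\ell}$ be the density of $O$ with respect to a noise. Let $(O,O')$ and $r^+$ be the output and the residual of a channel with two blocks $(M,B)$ and $(\sqrt\delta M',\sqrt\delta B')$.
\begin{enumerate}[(i)]
\item $\nabla\ell(O)=\dE[M+Br\mid O]$.
\item Given $(X,y,O)$, the vectors $O'$ and $r^+$ are Gaussian, with means $\sqrt\delta(M'+B'r)$ and $r$, and with covariances at most $C/N$.
\item $\frac{d}{d\delta}\Ent(O,O')=\frac12\dE\big|\dE[M'+B'r^+\mid O,O']\big|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $(X,y)$, the logarithm of the density of $O$ with respect to a noise has gradient $N$ times
\[
O-(I-BB^*)^{-1}(O-M-By)=M+Br.
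\]
Averaging gives (i). Given $(X,y)$, the cross covariance of $O'$ and $O$ is $-\sqrt\delta B'B^*/N$. Regression then gives the stated mean of $O'$, and its covariance is at most $I/N$. The claim on $r^+$ follows from
\[
(I-B^*B-\delta B'^*B')r^+=(I-B^*B)r-\sqrt\delta B'^*(O'-\sqrt\delta M').
\]
For (iii), running the Ornstein--Uhlenbeck process on $O'$ for a time $s$ replaces $\delta$ by $\delta e^{-2s}$. By de Bruijn's identity \cite[Section 5.2]{BGL}, the derivative in $s$ of $\Ent(O,O')$ is $-\dE|\nabla_{O'}\ell^+|^2$, where $e^{N\ell^+}$ is the density of $(O,O')$. We conclude by (i).
\end{proof}

Let $n=k+m$. Matrices of size $n\times n$ are split in blocks of sizes $k$ and $m$. For $t\in[0,1]$ and an $n\times n$ matrix $h\succeq0$ with $t\rho^2+\|h_{22}\|_\op\leq(1+\rho^2)/2$, consider the channel in $\cS^N\oplus\dR^{N\times n}$ defined by
\[
M+By=\Big(\sqrt t\,(A\cdot X+\rho J_Xy),\ (X,y)\,h^{1/2}\Big).
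\]
Below, $h$ stays in a bounded set and the constants are uniform. We set
\[
H_N(t,h)=\Ent(O),\qquad u=(X,r)\in\dR^{N\times n},\qquad\bar u=\dE[u\mid O],\qquad q_N(t,h)=\dE[\bar u\tp\bar u].
\]
Then $H_N(1,0)=\Ent(W^\tau)$. All moments of $|u|$ are bounded, and $(q_N)_{11}\preceq I$.

Increasing $t$, or adding a positive semidefinite matrix to $h$, is the same as adding a block to the channel, up to a deterministic rotation and independent noise. By Lemma \ref{le:channel}(ii), $\bar u$ is a martingale under this operation. Hence \emph{$q_N$ is non-decreasing in $t$ and in $h$} for the order $\preceq$. By Lemma \ref{le:channel}(iii),
\begin{equation}\label{eq:derivatives}
\nabla_hH_N=\tfrac12q_N,\qquad\partial_tH_N=\tfrac12\dE\big|\dE[A\cdot X+\rho J_Xr\mid O]\big|^2.
\end{equation}
For fixed $N$, these expressions are continuous in $(t,h)$, since the conditional densities are Gaussian with continuous parameters.

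Let $\hat A\in\cS^n$ be such that $\hat A\cdot(X,r)$ is the expression $A\cdot X+\rho J_Xr$ with $P_V^\perp$ omitted in \eqref{eq:J}. The difference is $O(|X\tp r|)$, and $\dE|X\tp r|^2\leq C/N$. Define the polynomial $\xi(R)=\sum_a\langle\hat A_a,R^{\otimes p_a}\hat A_a\rangle$. If $u'$ is a copy of $u$, independent given $O$, then
\begin{equation}\label{eq:xi}
2\partial_tH_N=\dE\,\xi(u\tp u')+O(N^{-1/2}).
\end{equation}

\subsection{Concentration of the overlap}

The next lemma is a version, for our channels, of the overlap concentration known in Bayesian inference \cite{Bar}.

\begin{lemma}\label{le:overlap}
Let $\Delta_N(t,h)=\Tr\big(q_N(t,h+\delta I)-q_N(t,h)\big)$. Then
\[
|2\partial_tH_N-\xi(q_N)|\leq C\Delta_N^{1/4}+C_\delta N^{-1/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:xi}, Cauchy--Schwarz and the moment bounds, it is enough to show that
\[
\dE|u\tp u'-q_N|\leq C\sqrt{\Delta_N}+C_\delta N^{-1/2}.
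\]

\emph{Step 1: $u\tp u'$ is close to $\bar u\tp\bar u$.} Add the block $O'$ which changes $h$ into $h+\delta I$. Let $u^+=(X,r^+)$ and $\bar u^+=\dE[u^+\mid O,O']$, so that $\dE|\bar u^+-\bar u|^2=\Delta_N$. Let $e=e(O)\in\dR^{N\times n}$ be a unit top eigenvector of $\Cov(u\mid O)$. By Lemma \ref{le:channel}(ii), both $\langle e,O'\rangle/\sqrt\delta$ and $\langle e,u^+\rangle$ are within $C_\delta N^{-1/2}$ of $\langle e,u\rangle$ in $L^2$. The first one is a function of $(O,O')$, so the same bound holds for $\langle e,\bar u^+\rangle$. Consequently
\[
\dE\|\Cov(u\mid O)\|_\op=\dE\langle e,u-\bar u\rangle^2\leq2\Delta_N+C_\delta/N.
\]
Now $u\tp u'-\bar u\tp\bar u=(u-\bar u)\tp u'+\bar u\tp(u'-\bar u)$. By conditional independence, the mean norm of each term is at most $C(\dE\|\Cov(u\mid O)\|_\op)^{1/2}$.

\emph{Step 2: $\bar u\tp\bar u$ is close to $q_N$.} The function $\ell$ is invariant under $\mathrm O(N)$, so the law of $\ell(O)$ given $X$ does not depend on $X$. Given $X$, the output is Gaussian with covariance at most $C/N$. The Poincar\'e inequality and Lemma \ref{le:channel}(i) show that $\ell(O)$ has variance at most $C/N$.

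Fix a unit vector $v\in\dR^n$, and now add the block $O'$ which changes $h$ into $h+\delta vv\tp$. With $e^{N\ell^+}$ the density of $(O,O')$, set
\[
G=\Ent\big(\cL(O'\mid O)\big)=\dE[\ell^+(O,O')\mid O]-\ell(O).
\]
Its variance is at most $C/N$. The conditional mean of $O'$ is $\sqrt\delta\,\bar uv$, so \eqref{eq:T2} gives $2G/\delta\geq|\bar uv|^2$. On the other hand, \eqref{eq:derivatives} and monotonicity give $2\dE G/\delta\leq v\tp q_Nv+\Delta_N$. Since $v\tp q_Nv=\dE|\bar uv|^2$, it follows that
\[
\dE\big||\bar uv|^2-v\tp q_Nv\big|\leq2\Delta_N+C_\delta N^{-1/2}.
\]
We conclude by polarization, as $\Delta_N$ is bounded.
\end{proof}

\subsection{Proof of Proposition \ref{prop:limit}}

We start with $t=0$. Apart from an independent noise, the output is then $O=XL+G$, where $L$ is a deterministic $k\times n$ matrix. The matrix $G$ is independent of $X$ and has independent centered Gaussian rows with covariance $\Sigma_1/N$, where $\Sigma_1\succeq\frac{1-\rho^2}2I$. Neither $L$ nor $\Sigma_1$ depends on $N$. Couple $X$ with a noise $g'$ so that $\dE|X-g'|^2\leq C/N$, and let $\widetilde O=g'L+G$. By convexity, the relative entropy of $O$ with respect to $\widetilde O$ is $O(1)$. The logarithm of the density of $\widetilde O$ is an affine function of the Gram matrix, whose mean is $\Sigma_2=L\tp L+\Sigma_1$ for both $O$ and $\widetilde O$. Hence, uniformly in $h$,
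\begin{equation}\label{eq:initial}
H_N(0,h)=\tfrac12\big(\Tr\Sigma_2-n-\log\det\Sigma_2\big)+O(1/N).
\end{equation}

On symmetric matrices, the gradient of $\xi$ is given by
\[
\langle\nabla\xi(q),R\rangle=\sum_ap_a\big\langle\hat A_a,(R\otimes q^{\otimes(p_a-1)})\hat A_a\big\rangle.
\]
So for $q\succeq0$, the matrix $\nabla\xi(q)$ is positive semidefinite and non-decreasing in $q$. Its block $22$ is $\rho^2$ times the matrix of $\bigoplus_aq_{11}^{\otimes(p_a-1)}$ in the basis $(e_\alpha)$. This block is at most $\rho^2I$ when $q_{11}\preceq I$. Given two dimensions $N$ and $N'$, define
\[
b(t,h)=\int_0^1\nabla\xi\big(\theta q_N(t,h)+(1-\theta)q_{N'}(t,h)\big)d\theta.
\]
This field is continuous, bounded, positive semidefinite and non-decreasing in $h$. It satisfies $b_{22}\preceq\rho^2I$ and $\xi(q_N)-\xi(q_{N'})=\langle b,q_N-q_{N'}\rangle$.

Let $j_*$ be a large integer and $\delta=j_*^{-2}$. For $1\leq j\leq j_*+1$, we solve
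\[
h_j'(s)=b(1-s,h_j(s)),\qquad h_j(0)=j\delta I,\qquad0\leq s\leq1,
\]
by taking limits of the Euler schemes along a common sequence of step sizes. The bound on $b_{22}$ keeps $(1-s,h_j(s))$ in the allowed domain. Since $b$ is monotone, each Euler step preserves the inequality $h_{j+1}\succeq h_j+\delta I$, which therefore holds for all $s$. By monotonicity of $q_N$, we get a telescoping bound:
\begin{equation}\label{eq:telescope}
\sum_{j\leq j_*}\Delta_N(1-s,h_j(s))\leq\Tr q_N(1-s,h_{j_*+1}(s))\leq C,
\end{equation}
and likewise for $N'$. Let $D=H_N-H_{N'}$. By \eqref{eq:derivatives} and the choice of $b$,
\[
2\frac d{ds}D(1-s,h_j(s))=-\big(2\partial_tH_N-\xi(q_N)\big)+\big(2\partial_tH_{N'}-\xi(q_{N'})\big).
\]
We integrate in $s$ and average over $j\leq j_*$. Lemma \ref{le:overlap} and \eqref{eq:telescope} show that, for some $j$,
\[
|D(1,j\delta I)-D(0,h_j(1))|\leq Cj_*^{-1/4}+C_\delta\min(N,N')^{-1/4}.
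\]
Also $|D(1,j\delta I)-D(1,0)|\leq C/j_*$ by \eqref{eq:derivatives}. In view of \eqref{eq:initial}, $\limsup_{N,N'\to\infty}|D(1,0)|\leq Cj_*^{-1/4}$. As $j_*$ is arbitrary, $\Ent(W^\tau)$ is a Cauchy sequence. \qed

\section{Invariant observables}\label{sec:invariant}

\subsection{Reduction to finitely many patterns}

If $\varphi$ is invariant, the law of $\varphi(W^\tau)$ given $X$ does not depend on $X$. Given $X$, the family $W^\tau$ is Gaussian with covariance at most $C_\tau/N$. Hence
\begin{equation}\label{eq:variance}
\mathrm{Var}\,\varphi(W^\tau)\leq C_\tau\lambda^2/N\qquad\text{for all invariant $\lambda$-Lipschitz $\varphi$.}
\end{equation}
A \emph{restriction} is a map $\pi$ which keeps some, possibly all, of the tensors of a family. Note that $\pi W^\tau$ is again given by a pattern, which we denote by $\pi\tau$.

\begin{proposition}\label{prop:patterns}
For all $\lambda,\veps>0$ there is a finite set of patterns $\cT$ such that the following holds for large $N$ and every invariant $\lambda$-Lipschitz $\varphi$. There are a function $\bar\varphi$ with $\sup|\bar\varphi-\varphi|\leq\veps$ and a probability vector $(w_\tau)_{\tau\in\cT}$ such that, for $T$ of law $\Gamma^{\bar\varphi}$ and every restriction $\pi$,
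\[
\dW\Big(\Gamma^{\bar\varphi},\sum_\tau w_\tau\cL(W^\tau)\Big)\leq\veps,\qquad\sum_\tau w_\tau\Ent(\pi W^\tau)\leq\Ent(\pi T)+\veps.
\]
\end{proposition}

\begin{proof}
Take $\bar\varphi$ and $T=T'+D+D'$ from Proposition \ref{prop:tilt}, with $C_k\gamma(k)\leq\eta$ for the constant of \eqref{eq:star}. Enlarge $V$ so that its dimension is exactly $k$. As $\Gamma^{\bar\varphi}$ is invariant, we may apply an independent uniform rotation to all variables. Let $X$ be a uniform frame with range $V$, and write $\Pi_VT'=A\cdot X+J_Xy$ with $P_Vy=0$. Set $\Sigma=y\tp y$. By invariance, $y=U\Sigma^{1/2}$, where $(X,U)$ is a uniform frame with $k+m$ columns, independent of $(A,\Sigma)$. We have
\[
|(A,\Sigma^{1/2})|=|\Pi_VT'|\leq C_k\|T\|+|D|+C_k\|D'\|.
\]
By \eqref{eq:moments}, there is $R=R(k,\lambda,\eta)$ such that the distance of $(A,\Sigma^{1/2})$ to the ball of radius $R$ is at most $3\eta$ in $L^2$. Fix a finite $\eta$-net of the pairs in this ball whose second entry is positive semidefinite.

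We now modify $T'$ in three ways. We move $(A,\Sigma^{1/2})$ to a nearest point of the net. We replace $U$ by $P_V^\perp g$ for a noise $g$ coupled with it. We add a noise in the space $\cS^k\cdot X$, whose dimension is bounded. The last two changes are $O(N^{-1/2})$ in $L^2$ for the Euclidean norm. For large $N$, we obtain a $(k,6\eta,\gamma(k))$-approximation whose approximant is a mixture of finitely many laws $\cL(W^\tau)$, where $\Sigma$ may be singular.

The operation $T'\mapsto T'_\rho$ changes $(k,A,\Sigma)$ into $(k,\rho A,\rho^2\Sigma+(1-\rho^2)I)$, which is a pattern. Let $\cT$ be the set of patterns obtained for all $k\leq k_*$. The restriction of an approximation is an approximation, so Lemma \ref{le:entropy} applies to each $\pi T$. Moreover
\[
\sum_\tau w_\tau\Ent(\pi W^\tau)\leq\Ent(\pi T'_\rho)+N^{-1}\log\#\cT.
\]
We conclude by choosing $\rho$, $\eta$ and $\gamma$ in this order, as in the proof of Theorem \ref{th:variational}.
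\end{proof}

\subsection{Proofs of Theorem \ref{th:laplace} and Corollary \ref{cor:finite}}

\begin{proof}[Proof of Theorem \ref{th:laplace}]
The first claim is Proposition \ref{prop:limit}. By \eqref{eq:Gibbs} and Proposition \ref{prop:patterns}, for large $N$,
\[
0\leq\Lambda(\varphi)-\max_{\tau\in\cT}\big(\dE\varphi(W^\tau)-\Ent(W^\tau)\big)\leq(\lambda+3)\veps.
\]
Since $\cT$ is finite, we may replace $\Ent(W^\tau)$ by $\cI(\tau)$ with an error $o(1)$. It remains to rename $\veps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Let $\lambda=(K+1)/\veps$. We apply Theorem \ref{th:laplace}, with error $1/2$, to the $2\lambda$-Lipschitz function $\lambda|\varphi-\varphi'|$. By \eqref{eq:variance} and $\cI\geq0$, we get $\Lambda(\lambda|\varphi-\varphi'|)\leq\lambda\veps+1$ for large $N$. Markov's inequality bounds the probability by $e^{-N(\lambda\veps-1)}=e^{-KN}$.
\end{proof}

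\subsection{Proof of Theorem \ref{th:minmax}}

Let $[T]_R=T\min(1,R/\|T\|)$, which is a $2$-Lipschitz retraction. If $\varphi$ is a min-max function, then $\varphi^R(T)=\varphi([T]_R)$ is invariant, bounded and Lipschitz, uniformly in $N$. By \eqref{eq:tail}, \eqref{eq:T2} and \eqref{eq:variance},
\begin{equation}\label{eq:norm}
\dP(\|W^\tau\|\leq R)\to1\qquad\text{if }R>c_0+\sqrt{2\cI(\tau)}.
\end{equation}
It is thus enough to prove convergence for min-max functions. We do so by induction on the depth, for all lists of orders at once.

\emph{Step 1: from $W$ to $W^\tau$.} The family $W^\tau$ is a polynomial in $X$, $g$ and $W$, built from tensor products and from the action of $P_V=XX\tp$ on legs. Replace $X$ by a noise $g'$ with $|X-g'|\to0$ in probability. This changes $W^\tau$ by $o(1)$ in injective norm. After this replacement, every entry of $\mathbf s(W^\tau,x_1,\ldots,x_d)$ is a polynomial in the entries of $\mathbf s((W,g,g'),x_1,\ldots,x_d)$, where the columns of $g$ and $g'$ are seen as additional Gaussian tensors of order one. So convergence at depth $d$ for $W$, for all lists of orders, implies convergence at depth $d$ for all patterns. At depth $0$, the list $\mathbf s(W)$ converges by the law of large numbers.

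\emph{Step 2: the induction.} Changing signs if needed, let $\varphi(T)=\max_{|x|\leq1}\psi(T,x)$, where $\psi$ is a min-max function of depth $d-1$ of the family $(T,x)$. We may assume that $\psi(T,x)=\psi(T,x/|x|)$ for $|x|>1$. Let $R=c_0+2$ and $\psi^R(T,x)=\psi([T]_R,x)$. Let $L\geq2\sup|\psi^R|+1$ be a Lipschitz constant of $\psi^R$ for all $N$. By \eqref{eq:tail} and \eqref{eq:variance}, it suffices to show that $v_N=\dE\varphi^R(W)$ converges.

Let $\pi$ be the restriction which forgets $x$. For a pattern $\tau$ of the enlarged family, set
\[
v_N(\tau)=\dE\psi^R(W^\tau)-L\sqrt{2\Ent(\pi W^\tau)}.
\]
Since $\psi^R(T,x)\leq\varphi^R(T)$, \eqref{eq:T2} gives $v_N\geq v_N(\tau)$. This is the planting method, as in \cite{AC}. We show that it is sharp. For $\beta\geq2$ and a noise $g$ in $\dR^N$, let
\[
\Phi(T)=\frac1N\log\dE_g\,e^{N\beta\psi^R(T,g)},\qquad\chi(T,x)=\beta\psi^R(T,x)-\Phi(T).
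\]
Restricting $g$ to a ball of radius $1/\beta$ around a maximizer shows that $\Phi\geq\beta\varphi^R-C\log\beta$. We apply Proposition \ref{prop:patterns} to $\chi$, and let $(T,x)$ have law $\Gamma^{\bar\chi}$. As $\dE_ge^{N\chi(T,g)}=1$ and $|\bar\chi-\chi|\leq\veps$, we have $\Ent(T)\leq2\veps$ and $\dE\chi(T,x)\geq\Ent(T,x)-2\veps\geq-2\veps$. By \eqref{eq:T2},
\[
\dE\psi^R(T,x)\geq\dE\varphi^R(T)-\frac{C\log\beta+2\veps}\beta\geq v_N-2L\sqrt\veps-\frac{C\log\beta+2\veps}\beta.
\]
The proposition and the concavity of the square root then give $\sum_\tau w_\tau v_N(\tau)\geq v_N-\delta$, where $\delta=C(\sqrt\veps+\beta^{-1}\log\beta)$. We may take $\delta\leq1$ as small as we like.

As $\cT$ is finite, one pattern $\tau$ satisfies $v_N(\tau)\geq v_N-\delta$ along a subsequence on which $v_N$ tends to its upper limit. By the choice of $L$, this forces $\cI(\pi\tau)\leq1/2$. By \eqref{eq:norm}, $\psi^R(W^\tau)=\psi(W^\tau)$ with probability tending to one. The induction hypothesis and Proposition \ref{prop:limit} now show that $v_N(\tau)$ converges along the full sequence. Therefore
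\[
\liminf v_N\geq\lim v_N(\tau)\geq\limsup v_N-\delta,
\]
and $v_N$ converges.

\emph{Step 3: large deviations.} Let $f:\dR\to\dR$ be bounded and Lipschitz. If $R$ is large, \eqref{eq:tail} gives $\Lambda(f\circ\varphi)-\Lambda(f\circ\varphi^R)\to0$. We apply Theorem \ref{th:laplace} to $f\circ\varphi^R$ for the upper bound, and \eqref{eq:Gibbs} for the lower bound. Patterns with $\cI(\tau)>2\sup|f|$ are dominated by the pattern of $W$ itself. For the others, the retraction has no effect by \eqref{eq:norm}, if $R$ is large enough. We obtain
\[
\lim_N\Lambda(f\circ\varphi)=\sup_\tau\big(f(\varphi(\tau))-\cI(\tau)\big).
\]
By \eqref{eq:norm} again, the proposed rate function has compact level sets. The Laplace principle for bounded Lipschitz functions then implies the large deviation principle \cite[Section 1.2]{DE}. \qed

\end{document}
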